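\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
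\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Realization by parabolic connections and direct images]{Realization of
holomorphic bundles by parabolic connections and by direct images}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine, up to twist, which holomorphic bundles on a compact Riemann surface underlie a
parabolic connection with a prescribed monodromy group and prescribed types of local monodromy.
Such a bundle reduces to the reductive group generated by the logarithms of the local
monodromies, and we prove that every other obstruction is topological. For finite groups this
describes, up to twist, all the direct images $\phi_*\cO_X$ through Galois coverings of a given
curve, and it does so in each sufficiently ramified component of the Hurwitz space.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $Y$ be a compact connected Riemann surface. Take a local system on the complement of a finite
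subset $D\subset Y$, and suppose that the eigenvalues of its local monodromies are roots of unity.
It has a canonical extension to a holomorphic vector bundle $E$ on $Y$ with a logarithmic connection
$$\nabla\,:\,E\,\longrightarrow\, E\otimes K_Y(D)$$
whose residues have their eigenvalues in $[0,1)$ \cite{De}. With these eigenvalues as weights,
$(E,\nabla)$ is a parabolic connection.

The basic examples are direct images. Let $\phi:X\to Y$ be a ramified Galois covering with group
$\Gamma$, and let $V_\rho$ run over the irreducible representations of $\Gamma$. Then
\begin{equation}\label{e:iso}
\phi_*\cO_X\,=\,\bigoplus_\rho E_\rho\otimes V_\rho^*\,,\qquad
E_\rho\,=\,(\phi_*\cO_X\otimes V_\rho)^\Gamma ,
\end{equation}
and $E_\rho$ is the canonical extension of the local system given by $\rho$. By Alfaya and Biswas
\cite{AB}, parabolic direct images preserve polystability and commute with the nonabelian Hodge
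correspondence. The underlying vector bundles $E_\rho$ need not be semistable, and it is an old
problem to decide which ones occur. More generally, one can fix a linear group $\Gamma$, finite or
not, and ask which holomorphic bundles underlie a parabolic connection with monodromy $\Gamma$.

Several parts of this question have been studied. The classical Riemann--Hilbert problem fixes the
singular points and the monodromy, and lets the residues vary by integers \cite{AnB}. The criteria
in \cite{BH} and \cite{BDP} fix the bundle and the residues, but give no control of the monodromy
group. For coverings of degree at most five, $\phi_*\cO_X$ can be approached through structure
theorems \cite{Mi}, \cite{CE}, \cite{Ca}; see \cite{FrV} for sextic coverings of the line. In
arbitrary degree $d$, Deopurkar and Patel \cite{DP} proved that every vector bundle of rank $d-1$ is
a Tschirnhausen bundle after a twist. This realizes one summand in \eqref{e:iso}, the one for the
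standard representation of the symmetric group $S_d$. Its stability for general coverings was
proved in \cite{CLV}. The other summands for $S_d$ were related to syzygies in \cite{CVZ}, for
$Y=\PP^1$. The arithmetic counterpart of the question is the problem of realizable Galois module
classes \cite{Mc}.

We answer the question up to twist. Let $\Gamma\subset\GL(V)$ be a finitely generated group acting
completely reducibly on $V$. Let $\cC\subset\Gamma$ be a set of allowed local monodromies as in
Definition \ref{d:datum}; if $\Gamma$ is finite, any generating union of nontrivial conjugacy classes
will do. The logarithms of the elements of $\cC$ generate the Lie algebra of a connected reductive
group $H$, whose connected center we denote by $Z$. The canonical extension of a $\Gamma$-local system
$\LL$ with local monodromies in $\cC$ comes from a principal $H$-bundle $P(\LL)$. The set $D$ is
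allowed to vary. Our first result is an Oka principle.

\begin{theorem}[Theorem \ref{t:oka}]\label{t:A}
For a holomorphic principal $H/Z$-bundle $\overline P$ on $Y$, the following statements are equivalent:
\begin{enumerate}
\item There is an $\LL$, with monodromy group equal to $\Gamma$, such that $P(\LL)/Z$ is holomorphically
isomorphic to $\overline P$.
\item There is an $\LL$ such that $P(\LL)/Z$ is topologically isomorphic to $\overline P$.
\end{enumerate}
They hold whenever $\overline P$ is topologically trivial.
\end{theorem}

No stability or generality is assumed, either for $\overline P$ or for $Y$. For example, every vector
bundle with trivial determinant is the canonical extension of a local system defined over $\Z$ with
unipotent local monodromies (Corollary \ref{c:Z}).

For finite groups we also control the twist and the component of the Hurwitz space, and we compute
$H$. Call a representation $\rho$ \emph{fixed point free} if no $\rho(\gamma)\neq 1$ has the
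eigenvalue $1$.

\begin{theorem}[Theorem \ref{t:hur}, Proposition \ref{p:H} and Corollary \ref{c:ind}]\label{t:B}
Let $\Gamma$ be a finite group. Then the following statements hold:
\begin{enumerate}
\item Fix an $H/Z$-bundle $\overline P$ on $Y$. Take any component of the Hurwitz space of connected
$\Gamma$-coverings of $Y$ of type $\cC$ with sufficiently many branch points in each conjugacy class
of $\cC$. Then every lift of $\overline P$ to $H$ which has the topological type of this component
comes from a covering in this component.
\item For each irreducible $\rho$ which is not fixed point free, take any vector bundle $W_\rho$ of rank
$\dim V_\rho$. There is a connected $\Gamma$-covering with $\PP(E_\rho)\cong\PP(W_\rho)$ for all these
$\rho$ at once if and only if some $\Gamma$-covering satisfies the congruences
$\deg E_\rho\equiv\deg W_\rho \pmod{\dim V_\rho}$.
\item The same holds for $S_d$-coverings whose local monodromies are transpositions, with $\rho$ running
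over the partition $(d-1,1)$ and one member of each pair of distinct conjugate partitions that are not hooks.
\end{enumerate}
\end{theorem}

The congruences are automatic when each $\deg W_\rho$ is divisible by $\dim V_\rho$. A twist is
unavoidable, because the $E_\rho$ have nonpositive degree. We do not determine the smallest twist, and
our method is transcendental, so it says nothing in positive characteristic.

The proofs insert small clusters of singular points into a given local system. This is an analytic form
of attaching rational tails, which is also the main device of \cite{DP}. A cluster usually changes the
bundle by a Hecke modification. We construct clusters for which this modification is central, so that
their remaining effect is small and can be prescribed to first order. A fine grid of them then imitates
any $\overline\partial$-operator in the weak topology, and a degree argument makes the result exact.
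This step follows the pattern of convex integration \cite{Gr} and of the grafting of many small
instantons \cite{Do}.

Section \ref{s:2} introduces the group $H$ and two facts on holomorphic structures. Section \ref{s:3}
treats Hecke modifications on the projective line, and the clusters are constructed in Section \ref{s:4}.
Theorem \ref{t:A} is proved in Section \ref{s:5}, and Theorem \ref{t:B} in Section \ref{s:6}.

\section{Parabolic connections and principal bundles}\label{s:2}

\subsection{The structure group}

Let $V$ be a finite dimensional complex vector space.

\begin{definition}\label{d:datum}
A \emph{monodromy datum} consists of a nontrivial finitely generated subgroup $\Gamma\subset\GL(V)$ acting
completely reducibly, and a generating subset $\cC\subset\Gamma\setminus\{1\}$ invariant under conjugation,
such that for every $\gamma\in\cC$:
\begin{enumerate}
\item the eigenvalues of $\gamma$ are roots of unity, and
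\item either $\gamma$ has finite order, or $\gamma^{-1}\in\cC$.
\end{enumerate}
\end{definition}

Fix a monodromy datum. For $\gamma\in\cC$, let $A_\gamma$ be the unique endomorphism of $V$ with eigenvalues
in $[0,1)$ such that $\exp(-2\pi\sqrt{-1}A_\gamma)=\gamma$. Let $\fh\subset\mathfrak{gl}(V)$ be the complex
Lie algebra generated by all the $A_\gamma$, and let $\fz$ be its center.

\begin{lemma}\label{l:H}
There is a connected reductive algebraic group $H\subset\GL(V)$ with Lie algebra $\fh$. It contains $\Gamma$,
and every $\Gamma$-invariant element of $\fh$ lies in $\fz$.
\end{lemma}

\begin{proof}
Each of $\gamma$ and $A_\gamma$ is a polynomial in the other. So $\Gamma$ and $\fh$ have the same invariant
subspaces and the same centralizer. In particular $V$ is a semisimple $\fh$-module. Hence
$\fh=\fz\oplus[\fh,\fh]$, where $[\fh,\fh]$ is semisimple and therefore algebraic. The space $\fz$ is spanned
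by the central components of the $A_\gamma$. On an irreducible summand $V'\subset V$ these act by the rational
numbers $\tr(A_\gamma|_{V'})/\dim V'$. So $\fz$ is the Lie algebra of an algebraic torus. Finally, $H$
contains the generators $\exp(-2\pi\sqrt{-1}A_\gamma)$ of $\Gamma$.
\end{proof}

Let $Z\subset H$ be the torus with Lie algebra $\fz$. We identify a cocharacter with its derivative
$\lambda\in\fh$, and write it as $z\mapsto z^\lambda$.

From now on, a \emph{local system} on a Riemann surface means a principal $\Gamma$-bundle $\LL$ on the
complement of a finite set of \emph{singular points}, with all its local monodromies in $\cC$. The total
space need not be connected. Local sections of a principal bundle are called \emph{frames}, and those of $\LL$
are called \emph{flat frames}. Let $z$ be a coordinate centered at a singular point, and let $s$ be a flat
frame which becomes $s\gamma$ after one positive turn. Then $s\,z^{A_\gamma}$ is a single valued frame of
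$\LL\times^\Gamma H$. We declare it to be a holomorphic frame at $z=0$. This does not depend on $s$ or $z$,
and it defines a holomorphic principal $H$-bundle $P(\LL)$ on the whole surface. The associated vector bundle
with fiber $V$ is the canonical extension, and it carries a parabolic connection in the sense of \cite{AB}.

An $H$-bundle $P$ can be twisted by a $Z$-bundle $M$, and we write $P\otimes M$ for the result. Two
$H$-bundles are twists of each other if and only if their quotients by $Z$ are isomorphic. On $Y$, topological
types of $H$-bundles are classified by $\pi_1(H)$. The type of $M$, called its degree, is a cocharacter of
$Z$. The homomorphism $\pi_1(Z)\to\pi_1(H)$ is injective.

\subsection{Holomorphic structures supported in a disc}

In this subsection $H$ can be any connected complex reductive group. Let $P_0$ be a holomorphic $H$-bundle on
$Y$. Let $U\subset Y$ be a disc with coordinate $z$, and let $s$ be a holomorphic frame of $P_0$ over $U$. For
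$\beta\in C_c^\infty(U,\fh)$, denote by $P_\beta$ the same smooth bundle with the holomorphic structure which
is unchanged outside $U$ and satisfies $\overline\partial s=s\,\beta\,d\overline z$ on $U$.

\begin{lemma}\label{l:beta}
Let $S\subset U$ be a nonempty open subset. Every holomorphic $H$-bundle $P$ which is topologically isomorphic
to $P_0$ is isomorphic to $P_\beta$ for some $\beta\in C_c^\infty(S,\fh)$. Moreover, $H^1(Y,\ad P_\beta)$ is
spanned by classes of forms with compact support in $S$.
\end{lemma}

\begin{proof}
Take $x\in S$. Both bundles are holomorphically trivial on the open Riemann surface $Y\setminus\{x\}$, so they
are isomorphic there. In frames at $x$ the isomorphism is a loop in $H$, which is contractible because the
topological types agree. Hence the isomorphism coincides, outside a small disc around $x$, with a smooth
isomorphism over $Y$. Transporting the holomorphic structure of $P$ gives $\beta$. The last statement follows
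from Serre duality, because a holomorphic section vanishing on $S$ is zero.
\end{proof}

Fix $\beta$, and fix $\eta_1,\ldots,\eta_h\in C_c^\infty(U,\fh)$ such that the forms $\eta_j\,d\overline z$ give
a basis of $H^1(Y,\ad P_\beta)$. For $t$ in the closed unit ball of $\C^h$, put
\begin{equation}\label{e:bt}
\beta_t\,=\,\beta+\textstyle\sum_j t_j\eta_j .
\end{equation}

\begin{lemma}\label{l:weak}
Let $\beta^n_t\in C_c^\infty(U,\fh)$ depend continuously on $t$ in the supremum norm. Assume that these
functions are uniformly bounded and supported in a fixed compact set, and that
$$\int_U(\beta_t^n-\beta_t)\,f\,dx\,dy\,\longrightarrow\,0\qquad(n\to\infty)$$
uniformly in $t$, for every continuous function $f$. Then for every sufficiently large $n$ there is a $t$ such
that $P_{\beta^n_t}\cong P_\beta$.
\end{lemma}

\begin{proof}
We first reduce to the case of uniform convergence. Put $\alpha=\beta^n_t-\beta_t$. The convolutions
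$\alpha*\frac1{\pi z}$ are equicontinuous, because the functions $\alpha$ are uniformly bounded. They tend to
zero at each point, uniformly in $t$, because $1/z$ is locally integrable. So they tend to zero uniformly on
compact sets. Take $\psi\in C^\infty_c(U)$ equal to $1$ on all the supports, and put
$\chi=\psi\cdot(\alpha*\frac1{\pi z})$. Then $\chi=o(1)$ and $\partial_{\overline z}\chi=\alpha+o(1)$ in the
supremum norm. Passing to the frame $s\exp(-\chi)$ replaces $\beta_t^n$ by
$$\Ad(e^{\chi})\beta^n_t+e^{\chi}\partial_{\overline z}e^{-\chi}\,=\,\beta^n_t-\alpha+o(1)\,=\,\beta_t+o(1).$$
This preserves the isomorphism class and the continuity in $t$. So we may assume that $\beta^n_t\to\beta_t$
uniformly in $(z,t)$.

Fix $p>2$, and let $\mathcal W$ be a closed complement of $H^0(Y,\ad P_\beta)$ in the Sobolev space
$W^{1,p}(Y,\ad P_\beta)$. Send $(\chi,t)\in\mathcal W\times\C^h$ to the transform of the
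$\overline\partial$-operator of $P_{\beta_t}$ by $\exp\chi$. This is a smooth map to the affine space of
$\overline\partial$-operators of class $L^p$. Its derivative at the origin is
$(\chi,t)\mapsto\overline\partial\chi+\sum t_j\eta_j\,d\overline z$, which is an isomorphism. The inverse function
theorem gives a smooth map $\kappa$, defined for $\beta'$ near $\beta$ in $L^p$ and with values in $\C^h$, such that
$$\kappa(\beta_t)\,=\,t\qquad\text{and}\qquad P_{\beta'}\,\cong\,P_{\beta_{\kappa(\beta')}}.$$
On a small closed ball around $0$, the continuous maps $t\mapsto\kappa(\beta^n_t)$ converge uniformly to the
identity. By Brouwer's fixed point theorem they have a zero for all large $n$.
\end{proof}

\section{Hecke modifications along constant directions}\label{s:3}

Take cocharacters $\lambda_1,\ldots,\lambda_k$ of $H$ and distinct points $a_1,\ldots,a_k\in\C$. Start with the
trivial $H$-bundle on $\PP^1$, with its frame $s$, and declare $s\,(z-a_i)^{\lambda_i}$ to be a holomorphic frame
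at $a_i$. We call the result the \emph{modification by $\lambda_i$ at $a_i$}.

An $H$-bundle on $\PP^1$ is called \emph{central} if its quotient by $Z$ is trivial. This is an open condition in
algebraic and in holomorphic families, because the trivial bundle on $\PP^1$ has no infinitesimal deformations.

\begin{proposition}\label{p:hecke}
Let $H_c\subset H$ be a maximal compact subgroup. Let $\lambda_1,\ldots,\lambda_k\in\sqrt{-1}\Lie(H_c)$ be
cocharacters whose sum lies in $\fz$. Then there are an integer $N\geq1$ and distinct points $a_{ij}\in\C$, where
$1\leq i\leq k$ and $1\leq j\leq N$, such that the modification by $\lambda_i$ at all the $a_{ij}$ is central.
\end{proposition}

\begin{proof}
Dividing by $Z$, we may assume that $\sum\lambda_i=0$, and we have to obtain the trivial bundle. Let $G$ be the
connected algebraic group generated by the images of the $\lambda_i$. Its Lie algebra $\fg$ is generated by the
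$\lambda_i$. It is the complexification of a subalgebra of $\Lie(H_c)$, so $G$ is reductive. The modification is a
$G$-bundle $Q_a$, where $a=(a_{ij})$. Every character of $G$ vanishes on $\sum\lambda_i$, so the class
$\sum[\lambda_i]\in\pi_1(G)$ has finite order. We take $N$ divisible by this order, so that $Q_a$ is topologically
trivial. Then $Q_a$ is trivial as soon as its quotient by the connected center of $G$ is trivial. Hence we may
assume that $G$ is semisimple and nontrivial. Let $\langle\ ,\ \rangle$ be the Killing form of $\fg$. Note that the
operators $\ad\lambda_i$ are all self-adjoint for one Hermitian inner product on $\fg$.

We will show that the Kodaira--Spencer map of the family $Q_a$ is surjective when $N$ is large and $a$ is general.
This is enough. Indeed, the family then dominates the stack of topologically trivial $G$-bundles on $\PP^1$, which
is smooth and connected, and the trivial bundle is an open point of this stack.

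Let $\fg^i_m$ be the sum of the eigenspaces of $\ad\lambda_i$ for the eigenvalues at most $m$. In the frame $s$, the
sections of $\ad Q_a$ near $a_{ij}$ are the series
\begin{equation}\label{e:ser}
\varphi\,=\,\textstyle\sum_m\varphi_m\,(z-a_{ij})^m\,,\qquad\varphi_m\in\fg^i_m .
\end{equation}
The Kodaira--Spencer class of $\partial/\partial a_{ij}$ is given, up to sign, by the cocycle $\lambda_i/(z-a_{ij})$.
Its Serre pairing with $\varphi\,dz$ is $\langle\lambda_i,\varphi_0\rangle$. Define increasing filtrations of $\fg$ by
$$F^i_0\,=\,\fg^i_0\cap\lambda_i^\perp\,,\qquad F^i_m\,=\,\fg^i_m\quad(m\neq0),$$
where $\perp$ refers to the Killing form. Let $\cM_a\subset\ad Q_a$ be the subsheaf defined by the conditions
$\varphi_m\in F^i_m$ in \eqref{e:ser}. Then the cokernel of the Kodaira--Spencer map is dual to
$H^0(\PP^1,\cM_a\otimes K_{\PP^1})$. We have to prove that this space vanishes.

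First consider constant subbundles. A subspace $W\subset\fg$ spans a subbundle of $\cM_a$ of degree $N\,d(W)$, where
$$d(W)\,=\,-\sum_{i}\sum_m m\,\dim\frac{W\cap F^i_m}{W\cap F^i_{m-1}}\,.$$
We claim that
\begin{equation}\label{e:neg}
d(W)\,\leq\,-1\qquad\text{for all }W\neq0 .
\end{equation}
Define $d_0(W)$ by the same formula with $\fg^i_m$ in place of $F^i_m$, and let $\pi_W$ be the Hermitian orthogonal
projection to $W$. Computing in an orthonormal basis of $W$ adapted to the filtration $W\cap\fg^i_m$, we get
$$\sum_m m\,\dim\frac{W\cap \fg^i_m}{W\cap \fg^i_{m-1}}\,\geq\,\tr(\pi_W\circ\ad\lambda_i),$$
with equality only if $\ad\lambda_i$ preserves $W$. Since $\sum\lambda_i=0$, we have $d(W)\leq d_0(W)\leq0$, and
$d_0(W)=0$ only if $W$ is an ideal. For an ideal $W$, the equality $d(W)=d_0(W)$ means that every $\lambda_i$ lies in
the ideal $W^\perp$. This forces $W=0$, and \eqref{e:neg} is proved.

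We pass to arbitrary subbundles by an argument of Grauert--M\"ulich type \cite{GM}. The parameters $a$ for which
$\cM_a$ has its generic splitting type
$$\cM_a\,\cong\,\textstyle\bigoplus_l\cO(m_l)\,,\qquad m_1\geq m_2\geq\cdots,$$
form a Zariski open subset $\Omega\subset\C^{kN}$, invariant under the translations of $\C$. Choose $w\geq1$,
independent of $N$, such that $F^i_{-w-1}=0$ and $F^i_w=\fg$ for all $i$. Let $r$ be the first index with
$m_r-m_{r+1}>2w$, or $r=\dim\fg$ if there is none. Let $W_a\subset\fg\otimes\C(z)$ be the generic fiber of the
subbundle $\bigoplus_{l\leq r}\cO(m_l)$.

Suppose that $a'\in\Omega$ is obtained from $a\in\Omega$ by changing one coordinate from $b$ to $b'$. Then
$\cM_a(-wb-wb')\subset\cM_{a'}$, so $W_a=W_{a'}$ by the choice of $r$. Any point of $\Omega$ can be joined to a general
point by such changes inside $\Omega$. Therefore $W_a$ is independent of $a$. It is then invariant under all the
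translations of $z$, so $W_a=W\otimes\C(z)$ for a subspace $W\subset\fg$. Now \eqref{e:neg} gives
$m_r\leq-N/\dim\fg$, and hence
$$m_1\,\leq\,2w\dim\fg-N/\dim\fg .$$
For large $N$ this is negative, and $H^0(\PP^1,\cM_a\otimes K_{\PP^1})=0$.
\end{proof}

\section{Clusters of singular points}\label{s:4}

A \emph{cluster} is a local system $\KK$ on $\C$ together with a single valued flat frame $s$ near infinity.

Let $\LL$ be a local system on a Riemann surface. Take a coordinate disc without singular points, a flat frame on it,
and a point $a$ in it. For small $\tau\in\C^*$ we can replace $\LL$ near $a$ by the pullback of $\KK$ through
$z\mapsto(z-a)/\tau$, gluing by the two flat frames. We say that $\KK$ is \emph{inserted at $a$ with scale $\tau$}.

Each $\gamma\in\cC$ gives an \emph{elementary cluster}, induced from the cyclic group generated by $\gamma$. If $\gamma$
has finite order $m$, it has $m$ singular points, each with monodromy $\gamma$. Otherwise it has two singular points,
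with monodromies $\gamma$ and $\gamma^{-1}$. Denote the singular points by $x_j$ and the corresponding logarithms by
$A_j$. They commute, and $\lambda_\gamma=\sum A_j$ is a cocharacter of $H$. After insertion at $a$ with scale $\tau$, a
holomorphic frame near $a$ is
\begin{equation}\label{e:el}
s\prod_j(z-a-\tau x_j)^{A_j}\,=\,s\,(z-a)^{\lambda_\gamma}\prod_j\Bigl(1-\frac{\tau x_j}{z-a}\Bigr)^{A_j}.
\end{equation}
So the insertions form a holomorphic family of bundles which specializes at $\tau=0$ to the modification by
$\lambda_\gamma$.

The \emph{admissible} clusters form the smallest class that contains the trivial and the elementary clusters, and that
is closed under moving the singular points and under inserting one cluster into another.

\begin{definition}\label{d:neutral}
An admissible cluster $\KK$ is \emph{neutral} if $P(\KK)$, extended to $\PP^1$ by the frame $s$, is central.
Equivalently, $P(\KK)$ has a holomorphic frame $e$ over $\C$ such that, near infinity,
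\begin{equation}\label{e:neu}
e\,=\,s\,z^\zeta\,v(z)\,,\qquad v(z)\,=\,1+\frac Bz+O(z^{-2}),
\end{equation}
where $\zeta$ is a cocharacter of $Z$ and $v$ is a holomorphic map to $H$. Such a frame is unique. We call $\zeta$ the
\emph{charge} and $B\in\fh$ the \emph{moment} of $\KK$.
\end{definition}

We will use the following case of a theorem of Seymour and Zaslavsky \cite{SZ}: the Haar average of a continuous map
from a compact connected Lie group to a finite dimensional real vector space equals its average over some finite subset.
By summing over cosets, the same holds for disconnected compact Lie groups.

\begin{lemma}\label{l:exist}
For every $\gamma\in\cC$ there is a neutral cluster obtained from the trivial one by inserting elementary clusters of
conjugates of $\gamma$, one of these conjugates being $\gamma$ itself.
\end{lemma}

\begin{proof}
The Zariski closure $L\subset H$ of $\Gamma$ is reductive. Choose maximal compact subgroups $L_c\subset L$ and
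$H_c\subset H$ with $L_c\subset H_c$. For a cocharacter $\lambda$, let $\Pi_\lambda$ be the parabolic subgroup of all
$g\in H$ such that $z^{-\lambda}gz^\lambda$ is holomorphic at $0$. Conjugating $\lambda$ by $\Pi_\lambda$ does not change
the modification by $\lambda$. Since $H=H_c\Pi_\lambda$, the cocharacter $\lambda_\gamma$ is conjugate under
$\Pi_{\lambda_\gamma}$ to some $\lambda\in\sqrt{-1}\Lie(H_c)$. For all $l\in L$, the cocharacters $\Ad(l)\lambda$ and
$\Ad(l)\lambda_\gamma$ then give the same modification.

The Haar average of $\Ad(l)\lambda$ over $L_c$ is $L$-invariant, so it lies in $\fz$ by Lemma \ref{l:H}. Hence there are
$l_1,\ldots,l_k\in L_c$ with $\sum\Ad(l_i)\lambda\in\fz$. Proposition \ref{p:hecke} now provides an integer $n$, points
$a_1,\ldots,a_n$ and elements $g_1,\ldots,g_n\in L$ such that the modification by $\Ad(g_i)\lambda_\gamma$ at $a_i$ is
central. This is a Zariski open condition on $(g_i)\in L^n$, so we can take all the $g_i$ in $\Gamma$. Multiplying them
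all on the left by $g_1^{-1}$, we can also assume that $g_1=1$. Finally, insert at $a_i$ the elementary cluster of
$g_i\gamma g_i^{-1}$ with a small scale. By \eqref{e:el} and openness, the resulting bundle is still central.
\end{proof}

\begin{proposition}\label{p:span}
The moments of the neutral clusters span $\fh$.
\end{proposition}

\begin{proof}
Let $\fb$ be their complex span. Take a neutral cluster $\KK$, with $e$ and $B$ as in \eqref{e:neu}.

We begin with a first order computation. Let $c_\tau$ be a holomorphic family of holomorphic maps from a small annulus
around a point $a\in\C$ to $H$. Assume that $c_0=1$, and that $\partial_\tau c_\tau|_{\tau=0}$ differs from $R/(z-a)$,
with $R\in\fh$, by a function holomorphic on the enclosed disc. Reglue $P(\KK)$ by declaring that $e\,c_\tau$ extends to
a holomorphic frame on this disc. For small $\tau$ there is a Birkhoff factorization $c_\tau=c^-_\tau c^+_\tau$,
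holomorphic in $\tau$, where $c^+_\tau$ extends to the inside, $c^-_\tau$ extends to the outside, and
$c^-_\tau(\infty)=1$. Then $e\,c^-_\tau$ is a holomorphic frame of the new bundle over $\C$, and
\begin{equation}\label{e:first}
c^-_\tau\,=\,1+\frac{\tau R}{z-a}+O(\tau^2).
\end{equation}

First let $a$ be a nonsingular point. Take any flat frame $s'$ near $a$, and write $e=s'u$. Use $s'$ to insert at $a$,
with scale $\tau$, a second neutral cluster with data $\zeta',v',B'$. Apart from the central factor $(z-a)^{\zeta'}$,
this is the regluing by
$$c_\tau\,=\,u^{-1}\,v'\Bigl(\frac{z-a}\tau\Bigr)\,u .$$
So the new cluster is neutral, with frame $e\,c_\tau^-(z-a)^{\zeta'}$. By \eqref{e:first} its moment is
$$B-a\zeta'+\tau\Ad(u(a)^{-1})B'+O(\tau^2).$$
This lies in $\fb$ for all small $\tau\neq0$, and hence so does the coefficient of $\tau$. As the second cluster is
arbitrary, $u$ takes its values in the closed subgroup of $H$ that preserves $\fb$.

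Now fix $\gamma\in\cC$. By Lemma \ref{l:exist} we can choose $\KK$ with a singular point $x$ around which some flat frame
$s'$ has monodromy $\gamma$. Then $u=(z-x)^{A_\gamma}g(z)$, where $g$ is a holomorphic map to $H$ near $x$, and
$$(z-x)\frac{du}{dz}\,u^{-1}\,=\,A_\gamma+(z-x)\Ad\bigl((z-x)^{A_\gamma}\bigr)\Bigl(\frac{dg}{dz}\,g^{-1}\Bigr).$$
The eigenvalues of $\ad A_\gamma$ lie in $(-1,1)$. So this expression tends to $A_\gamma$ as $z$ tends to $x$ along a ray.
It follows that $[A_\gamma,\fb]\subset\fb$. Therefore $\fb$ is an ideal of $\fh$.

Finally, move the singular point $x$ to $x+\tau$. This is the regluing by
$$c_\tau\,=\,g^{-1}\Bigl(1-\frac\tau{z-x}\Bigr)^{A_\gamma}g .$$
The new cluster is neutral, with moment $B-\tau\Ad(g(x)^{-1})A_\gamma+O(\tau^2)$. So the ideal $\fb$ contains a conjugate
of $A_\gamma$, and hence $A_\gamma$ itself. Since the $A_\gamma$ generate $\fh$, we conclude that $\fb=\fh$.
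\end{proof}

\section{Realization by parabolic connections}\label{s:5}

Let $\KK_1,\ldots,\KK_p$ be any neutral clusters whose moments $B_1,\ldots,B_p$ span $\fh$. They exist by Proposition
\ref{p:span}. Let $\zeta_l$ and $v_l$ be their data in \eqref{e:neu}.

\begin{proposition}\label{p:main}
Let $\LL_0$ be a local system on $Y$, and let $P$ be a holomorphic $H$-bundle which is topologically isomorphic to
$P(\LL_0)$. There is an integer $N_0$ with the following property. For all $N_1,\ldots,N_p\geq N_0$, and every holomorphic
$Z$-bundle $M$ of degree $-\sum N_l\zeta_l$, we have
$$P\otimes M\,\cong\,P(\LL)$$
for a local system $\LL$ obtained from $\LL_0$ by inserting $N_l$ copies of each $\KK_l$. All the insertions use one flat
frame on one disc.
\end{proposition}

\begin{proof}
Put $P_0=P(\LL_0)$. Choose a disc $U$ without singular points and a flat frame $s$ on it. Choose the coordinate so that $U$
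contains the closure of the open unit square $S$.

We first describe a single insertion. Take a closed disc $\Delta\subset S$ with center $a$ and radius $\varrho$. Insert
$\KK_l$ at $a$ with a scale $\tau$ such that $|\tau|/\varrho$ is small. The new bundle has the holomorphic frame
$s\,v_l((z-a)/\tau)\,(z-a)^{\zeta_l}$ over $\Delta$. The last factor is a twist by the $Z$-bundle $\cO(-\zeta_l\,a)$, of
degree $-\zeta_l$, and we set it aside. On the annulus $\varrho/2\leq|z-a|\leq\varrho$ put
$$\xi\,=\,\log v_l\Bigl(\frac{z-a}\tau\Bigr)\,=\,\frac{\tau B_l}{z-a}+O\bigl(|\tau|^2/\varrho^2\bigr).$$
Let $\psi$ be a smooth function which is $1$ near $\{|z-a|\leq\varrho/2\}$, vanishes near $\partial\Delta$, and satisfies
$|d\psi|=O(1/\varrho)$. Then $s\exp(\psi\xi)$ extends to a smooth frame of the untwisted bundle over $\Delta$, and it equals
$s$ near $\partial\Delta$. Using this frame, the new bundle is identified with
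$$P_\alpha\otimes\cO(-\zeta_l\,a)\,,\qquad\alpha\,=\,\xi\,\partial_{\overline z}\psi .$$
By the Cauchy--Pompeiu formula,
\begin{equation}\label{e:one}
|\alpha|\,=\,O\bigl(|\tau|/\varrho^2\bigr)\,,\qquad
\int_\Delta\alpha\,dx\,dy\,=\,-\pi\tau B_l+O\bigl(|\tau|^2/\varrho\bigr).
\end{equation}
For insertions in disjoint discs, the functions $\alpha$ add and the twists multiply.

Suppose that the proposition is false. Then for every $n\geq1$ there are integers $N^n_l\geq2n^2$ and a $Z$-bundle $M_n$ of
degree $-\sum N^n_l\zeta_l$ for which the conclusion fails.

Put $\delta=1/n$, and divide $S$ into $n^2$ square cells of side $\delta$. In the interior of each cell choose $2p$ disjoint
closed discs of radius $\delta/(10p)$, two for each index $l$. For each $l$ choose $N^n_l-2n^2$ extra discs in $S$, disjoint
from these and from each other. Let $O_n$ be the product of the bundles $\cO(-\zeta_l\,a)$ over all the discs. Then
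$M_n\otimes O_n^{-1}$ has degree zero. The $Z$-bundles of degree zero form a compact torus, so after passing to a subsequence
$M_n\otimes O_n^{-1}$ converges to some $M_\infty$. By Lemma \ref{l:beta}, applied to $H$ and to $Z$, we can write
\begin{equation}\label{e:eps}
P\otimes M_\infty\,\cong\,P_\beta\,,\qquad P\otimes M_n\otimes O_n^{-1}\,\cong\,P_{\beta+\varepsilon_n}\,,
\end{equation}
where $\beta\in C^\infty_c(S,\fh)$, and $\varepsilon_n\in C^\infty_c(S,\fz)$ tends to zero uniformly. Define $\beta_t$ as in
\eqref{e:bt}, with the $\eta_j$ supported in $S$.

Since the $B_l$ span $\fh$, we have $\beta_t(z)=\sum_l b_l(z,t)B_l$ for some continuous functions $b_l$ on the compact set
$\overline S\times\{|t|\leq1\}$. Fix $T>\max|b_l|$. In the cell with center $c$, insert $\KK_l$ at the centers of its two
discs, with the nonzero scales
$$\tau\,=\,-\frac{\delta^2}{\pi}\bigl(b_l(c,t)+T\bigr)\qquad\text{and}\qquad\tau\,=\,\frac{\delta^2}{\pi}\,T .$$
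This is possible for large $n$, because $|\tau|/\varrho=O(\delta)$. In the extra discs use scales which do not depend on $t$,
and which are so small that $|\alpha|\leq\delta$. We obtain local systems $\LL^n_t$ with
$$P(\LL^n_t)\,\cong\,P_{\beta^n_t}\otimes O_n\,,$$
where $\beta^n_t$ depends continuously on $t$.

By \eqref{e:one} the functions $\beta^n_t$ are uniformly bounded, and the integral of $\beta^n_t$ over the cell with center $c$ is
$$\delta^2\sum_l b_l(c,t)B_l+O(\delta^3)\,=\,\delta^2\beta_t(c)+O(\delta^3),$$
uniformly in $c$ and $t$. Hence the functions $\beta^n_t-\varepsilon_n$ satisfy the hypotheses of Lemma \ref{l:weak}. So for
large $n$ there is a $t$ with $P_{\beta^n_t-\varepsilon_n}\cong P_\beta$. Adding the $\fz$-valued function $\varepsilon_n$
twists both sides by the same $Z$-bundle. By \eqref{e:eps} we get $P(\LL^n_t)\cong P\otimes M_n$, which is a contradiction.
\end{proof}

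\begin{theorem}\label{t:oka}
Let $\overline P$ be a holomorphic $H/Z$-bundle on $Y$ which is topologically isomorphic to $P(\LL_0)/Z$ for some local system
$\LL_0$. Then $\overline P\cong P(\LL)/Z$ for a local system $\LL$ whose monodromy group is $\Gamma$. In particular, this holds
for every topologically trivial $\overline P$.
\end{theorem}

\begin{proof}
Put $P_0=P(\LL_0)$. Lemma \ref{l:beta} for the group $H/Z$ gives $\overline P\cong P_\beta/Z$, where $\beta$ has values in
$[\fh,\fh]$. Choose a finite subset of $\cC$ which generates $\Gamma$, and include among the $\KK_l$ the clusters given by
Lemma \ref{l:exist} for its elements. Now apply Proposition \ref{p:main} to $P=P_\beta$. The monodromy group of $\LL$, computed
in the flat frame used for the insertions, contains all these generators. For the last statement take $\LL_0$ to be trivial.
\end{proof}

When $H$ is semisimple there is no twist at all.

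\begin{corollary}\label{c:Z}
Let $G$ be a connected semisimple complex group, and let $\Gamma\subset G$ be a Zariski dense subgroup generated by finitely many
unipotent elements. Then every topologically trivial holomorphic $G$-bundle on $Y$ is the canonical extension of a local system
with monodromy group $\Gamma$ and unipotent local monodromies. In particular, every vector bundle of rank $r\geq2$ with trivial
determinant has a logarithmic connection with nilpotent residues and monodromy group $\SL(r,\Z)$.
\end{corollary}

\begin{proof}
Let $V$ be a faithful representation of $G$, and let $\cC$ be the set of all nontrivial unipotent elements of $\Gamma$. Then
$\Gamma\subset H\subset G$, so $H=G$. Apply Theorem \ref{t:oka}.
\end{proof}

\section{Realization by direct images}\label{s:6}

Let $\Gamma$ now be finite, and take $V=\bigoplus_\rho V_\rho$, so that
$$\fh\,\subset\,\C[\Gamma]\,=\,\textstyle\bigoplus_\rho\operatorname{End}(V_\rho).$$
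A local system on $Y$ is the same as a $\Gamma$-covering $\phi:X\to Y$, with $X$ smooth and possibly disconnected, whose local
monodromies lie in $\cC$. We write $P(\phi)$ for its $H$-bundle. A holomorphic function on a punctured disc of $X$ extends if and
only if it is bounded. It follows that the vector bundle associated to $P(\phi)$ and $V_\rho$ is the summand $E_\rho$ in
\eqref{e:iso}. Its degree is $-\sum_x\tr\rho(A_{\gamma_x})$, where $\gamma_x$ is the local monodromy at the branch point $x$.

\subsection{Components of the Hurwitz space}

Two coverings are called \emph{equivalent} if one is obtained from the other by moving the branch points, that is, if they lie in
the same connected component of the Hurwitz space. Equivalent coverings have topologically isomorphic bundles $P(\phi)$. Let
$c_1,\ldots,c_q$ be the conjugacy classes in $\cC$, and let $m_j$ be the order of the elements of $c_j$. The next lemma is the
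elementary part of an argument of Conway and Parker \cite[Appendix]{FV}.

\begin{lemma}\label{l:braid}
Let $\phi$ be a connected covering.
\begin{enumerate}
\item If $\phi$ has more than $|c_j|m_j$ branch points of class $c_j$, then it is equivalent to a covering obtained from a
connected one by inserting an elementary cluster of class $c_j$.
\item Up to equivalence, the result of inserting an elementary cluster of class $c_j$ into $\phi$ depends only on $j$ and on the
equivalence class of $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a standard system of loops around the branch points. In (1), some $\gamma\in c_j$ is the monodromy of at least $m_j+1$ of
them. By the braid moves $(g,\gamma)\mapsto(\gamma,\gamma^{-1}g\gamma)$ we can bring $m_j+1$ copies of $\gamma$ to the front. The
first $m_j$ of them form an elementary cluster. Removing it leaves the monodromy group unchanged, because one copy of $\gamma$
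remains.

In (2), the choice of a nonsingular point and a flat frame there is the choice of an unramified point of $X$, and these points form
a connected space. Changing the flat frame has the same effect as conjugating $\gamma$. The scale and the singular points of the
cluster also vary in connected families, and the insertion can be carried along any motion of the branch points of $\phi$.
\end{proof}

\begin{theorem}\label{t:hur}
For every holomorphic $H/Z$-bundle $\overline P$ on $Y$ there is an integer $n_0$ with the following property. Let $\phi$ be a
connected covering with at least $n_0$ branch points of each class $c_j$. Let $P$ be a holomorphic $H$-bundle which is topologically
isomorphic to $P(\phi)$ and satisfies $P/Z\cong\overline P$. Then $P\cong P(\phi')$ for some covering $\phi'$ equivalent to $\phi$.
\end{theorem}

\begin{proof}
Choose the clusters $\KK_1,\ldots,\KK_p$ of Section \ref{s:5} so that, for $j\leq q$, the cluster $\KK_j$ is given by Lemma
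\ref{l:exist} for an element of $c_j$. Let $\nu_{jl}$ be the number of singular points of class $c_j$ in $\KK_l$. It is a multiple
of $m_j$, and for $l\leq q$ it is nonzero exactly when $j=l$.

There are finitely many equivalence classes of connected coverings with at most $|c_j|m_j+\nu_{jj}$ branch points of each class
$c_j$. Choose a representative $\phi_0$ for each. If $P(\phi_0)/Z$ is topologically isomorphic to $\overline P$, choose also a lift
$P'$ of $\overline P$ which is topologically isomorphic to $P(\phi_0)$, as in the proof of Theorem \ref{t:oka}. Let $N_0$ be an
integer for which Proposition \ref{p:main} holds for all these pairs $(\phi_0,P')$.

Let $n_j$ be the number of branch points of $\phi$ of class $c_j$. Put $N_l=N_0$ for $l>q$. If $n_0$ is large enough, there are
$N_1,\ldots,N_q\geq N_0$ such that
$$|c_j|m_j\,\leq\,n_j-\sum_{l=1}^pN_l\,\nu_{jl}\,\leq\,|c_j|m_j+\nu_{jj}\qquad\text{for all }j .$$
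By Lemma \ref{l:braid}(1) we can remove elementary clusters from $\phi$ until exactly $n_j-\sum N_l\nu_{jl}$ branch points of class
$c_j$ remain. The result is equivalent to one of the coverings $\phi_0$. Inserting an admissible cluster is, up to equivalence, the
same as inserting several elementary ones. So Lemma \ref{l:braid}(2) shows that $\phi$ is equivalent to every covering obtained from
$\phi_0$ by inserting $N_l$ copies of each $\KK_l$.

In particular, $P(\phi)$ is topologically the twist of $P(\phi_0)$ by a $Z$-bundle of degree $-\sum N_l\zeta_l$. Hence a lift $P'$
has been chosen for $\phi_0$, and $P\cong P'\otimes M$ for a $Z$-bundle $M$ of that degree. Proposition \ref{p:main} now gives $\phi'$.
\end{proof}

\subsection{Relations among the summands}

By Theorem \ref{t:oka}, the group $H$ records all the holomorphic relations among the projective bundles $\PP(E_\rho)$. We compute
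its semisimple part when there is no restriction on the ramification.

\begin{proposition}\label{p:H}
Let $\cC=\Gamma\setminus\{1\}$. Then $[\fh,\fh]$ consists of all $(x_\rho)\in\bigoplus_\rho\fsl(V_\rho)$ such that $x_{\rho^*}$ is
the negative transpose of $x_\rho$ for every fixed point free $\rho$.
\end{proposition}

\begin{proof}
Let $\sigma$ be the linear anti-involution of $\C[\Gamma]$ with $\sigma(\gamma)=\gamma^{-1}$. Then $(\sigma x)_{\rho^*}$ is the
transpose of $x_\rho$, and $\sigma(A_\gamma)=A_{\gamma^{-1}}$. We have $A_\gamma+A_{\gamma^{-1}}=1-e_\gamma$, where $e_\gamma$ is
the projection to the fixed vectors of $\gamma$.

We claim that the elements $A_\gamma-A_{\gamma^{-1}}$ span the $(-1)$-eigenspace of $\sigma$. It suffices to treat a cyclic group of
order $m$. Identify its group algebra with the functions on its character group $\Z/m$. The $(-1)$-eigenspace consists of the odd
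functions, and the elements in question are the sawtooth functions
$$j\,\longmapsto\,-\frac2\pi\sum_{k\geq1}\frac{\sin(2\pi akj/m)}k\,,\qquad a\in\Z/m .$$
Let $f$ be an odd function orthogonal to all of them, and put $F(a)=\sum_jf(j)\sin(2\pi aj/m)$. Then $\sum_kF(ak)/k=0$ for all $a$.
If $f\neq0$, then $F\neq0$. Take an element $a$ of least order $m'$ with $F(a)\neq0$. The function $k\mapsto F(ak)$ on $\Z/m'$ is odd
and supported on the units, so it is a nonzero combination $\sum f_\chi\chi$ of odd Dirichlet characters modulo $m'$. Replacing $a$
by $ua$, we find that $\sum f_\chi\chi(u)L(1,\chi)=0$ for all units $u$. This contradicts Dirichlet's theorem that $L(1,\chi)\neq0$,
and the claim follows.

The algebra $[\fh,\fh]$ is the projection of $\fh$ to $\bigoplus\fsl(V_\rho)$ along the center of $\C[\Gamma]$. For each set
$o=\{\rho,\rho^*\}$, decompose the corresponding summand of $\bigoplus\fsl(V_\rho)$ into the $(-1)$-eigenspace $\mathfrak k_o$ and the
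$(+1)$-eigenspace $\mathfrak p_o$ of $\sigma$ (compare \cite{CT}). The pair $(\mathfrak k_o,\mathfrak p_o)$ is
$$\bigl(\mathfrak{so}(V_\rho),\,\operatorname{Sym}^2_0V_\rho\bigr),\qquad
\bigl(\mathfrak{sp}(V_\rho),\,\textstyle\bigwedge^2_0V_\rho\bigr)\qquad\text{or}\qquad
\bigl(\fsl(V_\rho),\,\fsl(V_\rho)\bigr),$$
according as $\rho$ is orthogonal, symplectic or not self-dual. The subscript $0$ denotes the traceless part.

By the claim, $[\fh,\fh]$ contains every $\mathfrak k_o$. So it is the sum of $\bigoplus\mathfrak k_o$ and a submodule of
$\bigoplus\mathfrak p_o$. Each $\mathfrak p_o$ is zero or a nontrivial irreducible $\mathfrak k_o$-module, except when
$\mathfrak k_o=\mathfrak{so}_2$. In that case it is the sum of two opposite nontrivial characters, and the semisimple algebra
$[\fh,\fh]$ contains both or neither. Hence the submodule is the sum of those $\mathfrak p_o$ in which some $e_\gamma$ has a nonzero
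component. Such a $\gamma$ exists if and only if some $\rho(e_\gamma)$ is not a scalar, that is, if and only if $\rho$ is not fixed
point free.
\end{proof}

Next take $\Gamma=S_d$ with $d\geq3$, and let $\cC$ be the class of transpositions. Then $A_\gamma=(1-\gamma)/2$, so $[\fh,\fh]$ is the
derived algebra of the Lie algebra generated by the transpositions. It was determined by Marin \cite[Th\'eor\`eme A]{Ma}:
\begin{equation}\label{e:marin}
[\fh,\fh]\,\cong\,\fsl(V_{(d-1,1)})\times\prod_{\{\mu,\mu'\},\ \mu\neq\mu'}\fsl(V_\mu)\times\prod_{\mu=\mu'}\mathfrak{osp}(V_\mu).
\end{equation}
Here $\mu$ runs over the partitions of $d$ which are not hooks, $\mu'$ is the conjugate partition, and $\mathfrak{osp}(V_\mu)$ is the
orthogonal or symplectic algebra of the pairing of $V_\mu$ with itself into the sign representation. The isomorphism is given by the
actions on the indicated spaces.

\begin{corollary}\label{c:ind}
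Let $\Lambda$ be one of the following sets of irreducible representations:
\begin{enumerate}
\item for any finite $\Gamma$ and $\cC=\Gamma\setminus\{1\}$, all those which are not fixed point free;
\item for $\Gamma=S_d$ and $\cC$ the transpositions, the partition $(d-1,1)$ and one member of each pair of distinct conjugate
partitions which are not hooks.
\end{enumerate}
For each $\rho\in\Lambda$ let $W_\rho$ be a vector bundle on $Y$ of rank $\dim V_\rho$. Assume that some covering, possibly
disconnected, satisfies $\deg E_\rho\equiv\deg W_\rho\pmod{\dim V_\rho}$ for all $\rho\in\Lambda$. Then there are a connected covering
and line bundles $L_\rho$ such that
$$E_\rho\,\cong\,W_\rho\otimes L_\rho\qquad\text{for all }\rho\in\Lambda .$$
\end{corollary}

\begin{proof}
Let $\phi_0$ be the given covering, and put $P_0=P(\phi_0)$. The congruences say that $\PP(W_\rho)$ is topologically isomorphic to the
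projective bundle associated to $P_0$ and $V_\rho$. By Lemma \ref{l:beta} it is obtained from the latter by some
$\beta_\rho\in C^\infty_c(U,\fsl(V_\rho))$. The map $[\fh,\fh]\to\bigoplus_{\rho\in\Lambda}\fsl(V_\rho)$ is surjective, by Proposition
\ref{p:H} in the first case and by \eqref{e:marin} in the second. So $(\beta_\rho)$ lifts to some $\beta\in C^\infty_c(U,\fh)$. Apply
Theorem \ref{t:oka} to $P_\beta/Z$, and recall that $Z$ acts on each $V_\rho$ by scalars.
\end{proof}

The congruences in Corollary \ref{c:ind} are clearly necessary, and the trivial covering satisfies them when each $\deg W_\rho$ is
divisible by $\dim V_\rho$. This completes the proof of Theorem \ref{t:B}.

\begin{remark}
For $d=3,4,5$ the algebra \eqref{e:marin} is $\fsl_2$, $\fsl_3\times\fsl_2$ and $\fsl_4\times\fsl_5$ respectively. These are the ranks
of the vector bundles in the structure theorems of \cite{Mi}, \cite{CE} and \cite{Ca}. Theorem \ref{t:hur} identifies the corresponding
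freely prescribable bundles in every degree, and for every Galois group, without using a structure theorem.
\end{remark}

\begin{thebibliography}{CVZ}

\bibitem[AB]{AB} D. Alfaya and I. Biswas, Pullback and direct image of parabolic connections and parabolic Higgs bundles,
arXiv preprint, March 2023.

\bibitem[AnB]{AnB} D. V. Anosov and A. A. Bolibruch, \textit{The Riemann--Hilbert problem}, Aspects of Mathematics E22, Vieweg, 1994.

\bibitem[BDP]{BDP} I. Biswas, A. Dan and A. Paul, Criterion for logarithmic connections with prescribed residues, arXiv:1703.09864.

\bibitem[BH]{BH} I. Biswas and V. Heu, On the logarithmic connections over curves, arXiv:1205.2676.

\bibitem[Ca]{Ca} G. Casnati, Covers of algebraic varieties II. Covers of degree 5 and construction of surfaces,
\textit{J. Algebraic Geom.} \textbf{5} (1996), 461--477.

\bibitem[CE]{CE} G. Casnati and T. Ekedahl, Covers of algebraic varieties I. A general structure theorem, covers of degree 3, 4 and
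Enriques surfaces, \textit{J. Algebraic Geom.} \textbf{5} (1996), 439--460.

\bibitem[CVZ]{CVZ} W. Castryck, F. Vermeulen and Y. Zhao, Scrollar invariants, syzygies and representations of the symmetric group,
\textit{J. Reine Angew. Math.} \textbf{796} (2023), 117--159.

\bibitem[CT]{CT} A. M. Cohen and D. E. Taylor, On a certain Lie algebra defined by a finite group, \textit{Amer. Math. Monthly}
\textbf{114} (2007), 633--639.

\bibitem[CLV]{CLV} I. Coskun, E. Larson and I. Vogt, Stability of Tschirnhausen bundles, arXiv:2207.07257.

\bibitem[De]{De} P. Deligne, \textit{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163,
Springer, 1970.

\bibitem[DP]{DP} A. Deopurkar and A. Patel, Vector bundles and finite covers, arXiv:1608.01711.

\bibitem[Do]{Do} S. K. Donaldson, The approximation of instantons, \textit{Geom. Funct. Anal.} \textbf{3} (1993), 179--200.

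\bibitem[FrV]{FrV} S. Frengley and S. Vemulapalli, Tschirnhausen bundles of sextic covers of $\PP^1$, arXiv:2604.04709.

\bibitem[FV]{FV} M. Fried and H. V\"olklein, The inverse Galois problem and rational points on moduli spaces, \textit{Math. Ann.}
\textbf{290} (1991), 771--800.

\bibitem[GM]{GM} H. Grauert and G. M\"ulich, Vektorb\"undel vom Rang 2 \"uber dem $n$-dimensionalen komplex-projektiven Raum,
\textit{Manuscripta Math.} \textbf{16} (1975), 75--100.

\bibitem[Gr]{Gr} M. Gromov, \textit{Partial differential relations}, Springer, 1986.

\bibitem[Ma]{Ma} I. Marin, L'alg\`ebre de Lie des transpositions, \textit{J. Algebra} \textbf{310} (2007), 742--774.

\bibitem[Mc]{Mc} L. R. McCulloh, Galois module structure of abelian extensions, \textit{J. Reine Angew. Math.} \textbf{375/376} (1987),
259--306.

\bibitem[Mi]{Mi} R. Miranda, Triple covers in algebraic geometry, \textit{Amer. J. Math.} \textbf{107} (1985), 1123--1158.

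\bibitem[SZ]{SZ} P. D. Seymour and T. Zaslavsky, Averaging sets: a generalization of mean values and spherical designs,
\textit{Adv. Math.} \textbf{52} (1984), 213--240.

\end{thebibliography}

\end{document}
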